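\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{rem}[Def]{Remark}
\newtheorem{ex}[Def]{Example}
\newtheorem{Not}[Def]{Notations}
\theoremstyle{plain}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Thm}[Def]{Theorem}

\newcommand{\mbZ}{\mathbb{Z}}
\newcommand{\mbA}{\mathbb{A}}
\newcommand{\mcG}{\mathcal{G}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Img}{Im}
\DeclareMathOperator{\ASpec}{ASpec}
\DeclareMathOperator{\Kdim}{K.dim}
\DeclareMathOperator{\gldim}{gl.dim}
\DeclareMathOperator{\projdim}{proj.dim}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\diag}{diag}

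\title{Colored quivers and counterexamples to Boyle's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{16D50 (Primary), 16P40, 16E10, 16K40, 18E10 (Secondary)}
\keywords{QI-ring; PCI-domain; V-ring; atom spectrum; colored quiver; free field}

\begin{document}

\begin{abstract}
We attach noetherian domains to colored quivers and compute their categories of torsion modules. As a consequence, we disprove Boyle's conjecture that a ring whose quasi-injective modules are all injective is hereditary: there are simple noetherian domains of every global dimension which have this property on both sides. We also construct a right PCI-domain which is not left Ore and has no simple injective left module. Hence none of the conditions PCI, QI, and V is left-right symmetric for domains.
\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
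\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Our purpose is to build noetherian domains whose torsion modules are prescribed in advance, and to apply them to two old problems on injective modules. A module $M$ is \emph{quasi-injective} if every homomorphism from a submodule of $M$ to $M$ extends to $M$. A ring is a \emph{right QI-ring} if all its quasi-injective right modules are injective, and a \emph{right V-ring} if all its simple right modules are injective. Every right QI-ring is a right noetherian right V-ring (see \cite{Boyle} and \cite{Byrd}).

Cozzens \cite{Cozzens} discovered principal ideal domains which are V-rings without being division rings, and further examples were given by Osofsky \cite{Osofsky} and Resco \cite{Resco}. Boyle \cite{Boyle} proved that hereditary noetherian V-rings are QI-rings. \emph{Boyle's conjecture} asserts that every right QI-ring is right hereditary (see \cite{Faith76}). The principal positive result is the following.

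\begin{Thm}[Faith \cite{Faith76}; see also Michler and Villamayor \cite{MichlerVillamayor}]
Let $R$ be a right QI-ring such that $R/I$ has nonzero socle for every proper essential right ideal $I$. Then $R$ is right hereditary. In particular, Boyle's conjecture holds in right Krull dimension at most one.
\end{Thm}

Cozzens and Johnson \cite{CozzensJohnson} found noetherian V-domains of arbitrary finite global dimension, so the conjecture does not extend to noetherian V-rings. Further partial results are in \cite{Kosler} and \cite{HuynhRizvi}, and an account of the subject is in \cite{JST}. We know of no earlier example of a non-hereditary QI-ring. Our main result shows that the conjecture fails in every Krull dimension greater than one, even when the QI condition is imposed on both sides.

\begin{Thm}[Theorem \ref{Thm:QI}]\label{Thm:IntroQI}
Let $K$ be a field and $\alpha$ an ordinal. There exists a $K$-algebra $R$ with the following properties.
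\begin{enumerate}
\item $R$ is a simple noetherian domain, and it is a left and right QI-ring.
\item The left and right Krull dimensions of $R$ are $\alpha$.
\item The global dimension of $R$ is $\alpha$ if $\alpha$ is finite, and is infinite otherwise.
\end{enumerate}
\end{Thm}

The second problem concerns symmetry. A ring $R$ is a \emph{right PCI-ring} if every cyclic right module not isomorphic to $R$ is injective. By Faith \cite{Faith73} and Damiano \cite{Damiano}, such a ring is either semisimple or a simple right noetherian right hereditary domain. For rings which are noetherian on both sides, the PCI condition is symmetric (Boyle and Goodearl \cite{BoyleGoodearl}). It has long been asked whether every right PCI-domain is left PCI, and whether every right V-domain is a left V-ring (see \cite{CozzensFaith}, \cite{JainLamLeroy}, and \cite{JST}). Both answers are negative.

\begin{Thm}[Theorem \ref{Thm:PCI}]\label{Thm:IntroPCI}
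Over any field, there exists a right PCI-domain which is a right QI-ring, is not left Ore, and has no nonzero finitely generated injective left module.
\end{Thm}

Theorem \ref{Thm:IntroQI} is obtained by iterating the next result, and Theorem \ref{Thm:IntroPCI} by modifying its proof. Fix an infinite cardinal $\kappa\geq|K|$ with $\kappa^{\aleph_0}=\kappa$. We call a noetherian $K$-algebra \emph{large} if it has cardinality $\kappa$ and contains the free field on $\kappa$ generators over $K$. That free field is itself large.

\begin{Thm}[Theorem \ref{Thm:Realization}]\label{Thm:IntroRealization}
Let $\{B_\lambda\}_{\lambda\in\Lambda}$ be a nonempty family of at most $\kappa$ large algebras. There exists a large simple domain $R$ whose categories of torsion right modules and torsion left modules are equivalent to $\prod_\lambda\Mod B_\lambda$ and $\prod_\lambda\Mod B_\lambda^{\op}$, respectively, and which satisfies
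\[
\gldim R=1+\sup_\lambda\gldim B_\lambda.
\]
\end{Thm}

The idea of adjoining a minimal atom comes from Kanda \cite{Kanda}. He places given colored quivers in an infinite chain and joins them by arrows of new colors. The resulting module over the free algebra on the colors has exactly one new atom, which is minimal, and repeating this step realizes many partially ordered sets as atom spectra (\cite[Proposition 7.22 and Theorem 7.23]{Kanda}). Two things prevent a direct application to Boyle's conjecture. The outcome is a Grothendieck category rather than a ring, and the new arrows create extensions among the old objects: already in \cite[Example 7.16]{Kanda}, the simple object ceases to be injective.

We use a chain of copies of a ring $B$, and we introduce one new color for each $B$-linear map from the chain to a finitely generated quotient of it. These colors rule out new extensions. The longest arrows of the various colors carry free generators of a free field as their values. This allows us to divide by the colors, and the quotients which preserve the chain form the required ring. The proof uses Cohn's theory of free fields \cite{CohnSkew,CohnFir}. Obtaining a noetherian ring as a dense subring of a complete ring is also familiar from commutative algebra; see, for instance, Heitmann \cite{Heitmann}.

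Section \ref{sec:Torsion} gives a criterion for a category to be the category of torsion modules over a domain. Section \ref{sec:Free} collects what we need about free fields. In section \ref{sec:Chain}, we define chain quivers and let the free field act on them. Theorem \ref{Thm:IntroRealization} is proved in section \ref{sec:Construction}, and Theorems \ref{Thm:IntroQI} and \ref{Thm:IntroPCI} in section \ref{sec:Examples}.

\begin{Not}
Rings have identities, and subrings share them. Modules are right modules unless we say otherwise, and $\Mod R$ is their category. A \emph{noetherian} ring is one which is noetherian on both sides. We write $\gldim$ and $\Kdim$ for the right global dimension and the right Krull dimension. A commutative field $K$ is fixed throughout. Statements in \cite{Kanda} are numbered as in its arXiv version.
\end{Not}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
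\section{Torsion modules over domains}\label{sec:Torsion}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section, we determine the torsion modules over a domain from its action on a projective object, and we draw the consequences for injectivity and dimensions.

Let $R$ be a domain. A module $M$ is \emph{torsion} if each of its elements is annihilated by a nonzero element of $R$, and \emph{divisible} if $Mr=M$ for all nonzero $r\in R$. We write $\Tors R$ for the full subcategory of torsion modules. A module fails to be torsion exactly when it contains a copy of $R$. Since $R$ has no nonzero torsion submodule, every essential extension of a torsion module is torsion.

We use the following standard facts (see \cite{GoodearlWarfield}). A right noetherian domain $R$ is right Ore, and its division ring of fractions $Q$ is an injective right $R$-module. If $R$ is also left noetherian, then a left module $E$ is torsion if and only if $Q\otimes_R E=0$.

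\begin{Def}\label{Def:Adapted}
Let $\mcG$ be a nonzero locally noetherian Grothendieck category, and let $O$ be a projective object having every noetherian object as a quotient. A domain $R$ with a ring homomorphism $R\to\End_{\mcG}(O)$ is \emph{adapted to $O$} if the following conditions hold.
\begin{enumerate}
\item[(A1)] Every nonzero $r\in R$ acts as a split monomorphism, and $O/rO$ is noetherian.
\item[(A2)] If $r,s\in R$, $r\neq0$, and $sO\subset rO$, then $s\in rR$.
\item[(A3)] For every epimorphism $\pi\colon O\to X$ with $X$ noetherian and every morphism $q\colon O\to X$, there is a nonzero $r\in R$ with $\pi r=q$.
\end{enumerate}
In this situation, define a functor $\Phi\colon\mcG\to\Mod R$ by
\[
\Phi(X)=\{q\in\Hom_{\mcG}(O,X)\mid\Img q\text{ is noetherian}\},
\]
where $R$ acts by composition on the right.
\end{Def}

\begin{Thm}\label{Thm:Recognition}
Let $R$ be adapted to $O$.
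\begin{enumerate}
\item The functor $\Phi$ is exact, preserves direct sums, and induces an equivalence $\mcG\to\Tors R$. For nonzero $r\in R$, we have $\Phi(O/rO)\cong R/rR$.
\item Every torsion $R$-module is divisible, and $R$ is simple and right noetherian.
\end{enumerate}
\end{Thm}

\begin{proof}
(1) Clearly $\Phi$ is additive and left exact. Let $X\to Y$ be an epimorphism and $q\in\Phi(Y)$. Some noetherian subobject of $X$ is mapped onto $\Img q$, and $q$ lifts to this subobject because $O$ is projective. Thus $\Phi$ is exact. It preserves direct sums, because a noetherian subobject of a direct sum lies in a finite subsum. Consequently it preserves sums of subobjects. Every nonzero $X$ has a nonzero noetherian subobject, which is a quotient of $O$, so $\Phi(X)\neq0$. Hence $\Phi$ is faithful and reflects isomorphisms.

By (A3), we have $qR=\Phi(\Img q)$ for each $q\in\Phi(X)$. Therefore every submodule $N$ of $\Phi(X)$ satisfies
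\[
N=\sum_{q\in N}qR=\Phi\Bigl(\sum_{q\in N}\Img q\Bigr).
\]
So $\Phi$ identifies the subobjects of $X$ with the submodules of $\Phi(X)$. Let $f\colon\Phi(X)\to\Phi(Y)$ be $R$-linear. Its graph is $\Phi(Z)$ for a subobject $Z$ of $X\oplus Y$. The projection $Z\to X$ is an isomorphism since its image under $\Phi$ is one, and $f$ is induced by $X\cong Z\to Y$. Thus $\Phi$ is full.

Let $r\neq0$. By (A3), the canonical morphism $O\to O/rO$ generates $\Phi(O/rO)$, and by (A2), its annihilator is $rR$. Hence $\Phi(O/rO)\cong R/rR$. The essential image of $\Phi$ is closed under direct sums and quotients and contains all the modules $R/rR$ with $r\neq0$, so it contains all torsion modules. Conversely, let $q\in\Phi(X)$. Applying (A3) to the epimorphism $O\to\Img q$ and the zero morphism, we find $r\neq0$ with $qr=0$. Hence $\Phi(X)$ is torsion.

(2) Let $r\neq0$, and take $r'\in\End_{\mcG}(O)$ with $r'r=1$. Each $q\in\Phi(X)$ equals $(qr')r$, so $\Phi(X)$ is divisible. If $I$ is a two-sided ideal containing $r$, then $R/I$ is torsion, hence divisible, and it is annihilated by $r$. So $I=R$. Finally, $R/rR$ is noetherian for each $r\neq0$ by (A1) and (1). Thus $R$ is right noetherian.
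\end{proof}

We recall some terminology from \cite[sections 2 and 4]{Kanda}. A nonzero object $H$ is \emph{monoform} if no nonzero subobject of $H$ embeds into $H/L$ for a nonzero subobject $L$. Monoform objects are uniform, and their nonzero subobjects are monoform. Two of them are equivalent if they have isomorphic nonzero subobjects. The equivalence classes $\overline{H}$ are called \emph{atoms}, and they form the \emph{atom spectrum} $\ASpec\mcG$. It is partially ordered by the rule that $\alpha\leq\beta$ when every representative of $\alpha$ has a subquotient representing $\beta$.

\begin{Prop}\label{Prop:Transfer}
Let $R$ be adapted to $O$.
\begin{enumerate}
\item $\Phi$ sends injective objects to injective $R$-modules, and
\[
\Ext^n_{\mcG}(X,Y)\cong\Ext^n_R(\Phi(X),\Phi(Y))
\]
for all objects $X,Y$ and all $n\geq0$.
\item If every quasi-injective object of $\mcG$ is injective, then $R$ is a right QI-ring.
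\item $\ASpec(\Mod R)$ is obtained from $\ASpec\mcG$ by adjoining a least element.
\end{enumerate}
\end{Prop}

\begin{proof}
(1) Let $J$ be injective in $\mcG$. The injective envelope of $\Phi(J)$ is torsion, so the inclusion of $\Phi(J)$ into it splits by Theorem \ref{Thm:Recognition} (1). Hence $\Phi(J)$ is injective. The isomorphism follows by applying $\Phi$ to an injective resolution of $Y$.

(2) Let $M$ be a quasi-injective $R$-module. If $M$ is not torsion, regard $R$ as a submodule of $M$. Every homomorphism from a right ideal to $M$ then extends to $M$, and in particular to $R$. So $M$ is injective by Baer's criterion. If $M$ is torsion, then $M\cong\Phi(X)$ for a quasi-injective object $X$, and $M$ is injective by (1).

(3) A monoform module equivalent to a torsion one is an essential extension of a torsion module, so it is torsion. Hence the atoms represented by torsion modules form a copy of the partially ordered set $\ASpec\mcG$. The module $R$ is monoform, because its proper quotients are torsion. Any monoform module $H$ which is not torsion contains $R$. Thus $\overline{H}=\overline{R}$, and every cyclic module is a subquotient of $H$. Since every atom has a cyclic representative, $\overline{R}$ is the least element.
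\end{proof}

We shall apply these results to $\mcG=\prod_{\lambda\in\Lambda}\Mod B_\lambda$, where the $B_\lambda$ are nonzero noetherian rings. An object $(X_\lambda)_\lambda$ of this category is noetherian if and only if all the $X_\lambda$ are finitely generated and almost all of them vanish. Projectivity, injectivity, and quasi-injectivity are tested in each component. We regard a $B_\lambda$-module as an object whose other components are zero.

\begin{Prop}\label{Prop:Dimension}
Let $R$ be adapted to an object $O$ of $\prod_{\lambda}\Mod B_\lambda$.
\begin{enumerate}
\item $\Kdim R=\sup_\lambda(\Kdim B_\lambda+1)$.
\item $\gldim R\leq1+\sup_\lambda\gldim B_\lambda$.
\item If $R$ is left noetherian and its torsion left modules are divisible, then equality holds in \textnormal{(2)}.
\end{enumerate}
\end{Prop}

\begin{proof}
For each $\lambda$, choose an epimorphism $\pi\colon O\to B_\lambda$ and, by (A3), a nonzero $r_\lambda\in R$ with $\pi r_\lambda=0$. The projective object $B_\lambda$ is then a direct summand of $O/r_\lambda O$. Hence $\Phi(B_\lambda)$ is a direct summand of $R/r_\lambda R$.

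(1) Let $\gamma$ be the right-hand side. Every finitely generated torsion module has Krull dimension less than $\gamma$. This applies to the factors of any descending chain of nonzero right ideals, so $\Kdim R\leq\gamma$. All the factors of the chain $R\supset r_\lambda R\supset r_\lambda^2R\supset\cdots$ are isomorphic to $R/r_\lambda R$. Hence $\Kdim R>\Kdim(R/r_\lambda R)\geq\Kdim B_\lambda$.

(2) We have $\projdim\Phi(B_\lambda)\leq\projdim(R/r_\lambda R)\leq1$. Thus $\Phi$ sends every projective object to a module of projective dimension at most one, and $\projdim\Phi(X)\leq1+\projdim X$ for all $X$. The global dimension is the supremum of the projective dimensions of cyclic modules, and a cyclic module is free or torsion.

(3) Suppose that $\gldim R=n<\infty$. We have $n\geq1$, since $R$ is a domain with nonzero torsion modules. Let $M$ be a finitely generated torsion module, and consider the left module $E=\Ext_R^n(M,R)$. A resolution of $M$ of length at most $n$ by finitely generated projective modules gives
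\[
\Ext_R^n(M,N)\cong N\otimes_R E
\]
for every $N$. Taking $N=Q$, we see that $E$ is torsion, and hence divisible. Therefore $N\otimes_R E=0$ whenever $N$ is torsion. By Proposition \ref{Prop:Transfer} (1), we obtain $\Ext^n_{B_\lambda}(X,Y)=0$ for all finitely generated $X$ and all $Y$. Thus $\gldim B_\lambda\leq n-1$ for all $\lambda$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Free fields}\label{sec:Free}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section, we state the results of Cohn on which the construction depends, and we show that a full linear matrix can be given a full leading part.

Let $C$ be a set, whose elements we call \emph{colors}, and let $S_C=K\langle s_c\mid c\in C\rangle$ be the free algebra. Put $C^+=C\amalg\{0\}$ and $s_0=1$. A matrix over $S_C$ is \emph{linear} if it is a finite sum $\sum_{c\in C^+}A_cs_c$, where the $A_c$ are matrices over $K$. An $n\times n$ matrix is \emph{full} if it is not the product of an $n\times(n-1)$ matrix and an $(n-1)\times n$ matrix.

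Let $D_C$ be the ring obtained from $S_C$ by universally inverting all full matrices. Thus a homomorphism from $S_C$ which makes every full matrix invertible extends uniquely to $D_C$, and $D_C$ is generated by the image of $S_C$ and the entries of the inverses.

\begin{Thm}[Cohn]\label{Thm:Cohn}\leavevmode
\begin{enumerate}
\item $D_C$ is a division ring containing $S_C$, called the \emph{free field}. A square matrix over $S_C$ is invertible over $D_C$ if and only if it is full.
\item For every square matrix $A$ over $S_C$, there are an identity matrix $I$ and invertible matrices $P,P'$ over $S_C$ such that $P\diag(A,I)P'$ is linear.
\item A linear $n\times n$ matrix $\sum_cA_cs_c$ fails to be full if and only if there are subspaces $U',V'\subset K^n$ with $\dim V'<\dim U'$ and $A_cU'\subset V'$ for all $c\in C^+$.
\end{enumerate}
\end{Thm}

\begin{proof}
(1) The algebra $S_C$ is a free ideal ring, so \cite[Theorem 7.5.13 and Corollary 7.5.14]{CohnFir} apply.

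(2) This is Higman's linearization by enlargement; see \cite[section 5.8]{CohnFir}.

(3) See \cite[Corollary 6.3.6]{CohnSkew} or \cite[Theorem 1]{FortinReutenauer}.
\end{proof}

\begin{rem}\label{rem:Free}
We record some immediate consequences.
\begin{enumerate}
\item In the universal property of $D_C$ and in the description of its generators, it suffices to use full \emph{linear} matrices.
\item Let $C'\subset C$. A full matrix over $S_{C'}$ remains full over $S_C$, as one sees by setting the other variables equal to zero. Hence $D_{C'}\subset D_C$, and $D_C$ is the union of the $D_{C'}$ with $C'$ finite. If $C$ is infinite and $|K|\leq|C|$, then $|D_C|=|C|$.
\item Reversing words and transposing preserves fullness. Hence $D_C$ has a $K$-linear anti-automorphism $d\mapsto d^*$ which fixes every $s_c$.
\end{enumerate}
\end{rem}

The next lemma is a form of the duality for degrees of Dieudonn\'e determinants studied by Hirai \cite{Hirai} and by Hirai, Iwamasa, Oki, and Soma \cite{HIOS}. We include a direct proof, which follows the pattern of Langton's semistable reduction \cite{Langton}.

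\begin{Lem}\label{Lem:Leading}
Let integers $m_c\geq0$ be given for $c\in C$, and put $m_0=0$. Let $L=\sum_{c\in C^+}A_cs_c$ be a full linear $n\times n$ matrix. After multiplying $L$ on both sides by invertible matrices over $K$, we can find integers $u_1,\ldots,u_n,v_1,\ldots,v_n$ with the following properties.
\begin{enumerate}
\item $(A_c)_{\alpha\beta}=0$ whenever $v_\alpha+m_c>u_\beta$.
\item Let $\overline{A}_c$ be obtained from $A_c$ by keeping the entries with $v_\alpha+m_c=u_\beta$ and replacing the others by zero. Then $\overline{L}=\sum_c\overline{A}_cs_c$ is full.
\end{enumerate}
\end{Lem}

\begin{proof}
Regard each $A_c$ as a map $U\to V$, where $U=V=K^n$. We consider increasing filtrations $(U_e)_{e\in\mbZ}$ and $(V_e)_{e\in\mbZ}$ which are zero for $e\ll0$ and are the whole space for $e\gg0$. Call such a pair \emph{admissible} if $A_cU_e\subset V_{e-m_c}$ for all $c$ and $e$. Admissible pairs exist, because only finitely many $A_c$ are nonzero. For an admissible pair, put
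\[
\mu=\sum_{e\in\mbZ}(\dim V_e-\dim U_e).
\]
This is a finite sum. Its terms are nonnegative by Theorem \ref{Thm:Cohn} (3), since $A_cU_e\subset V_e$ for all $c$. Choose an admissible pair with $\mu$ minimal, and choose bases of $U$ and $V$ compatible with the filtrations. Let $u_\beta$ and $v_\alpha$ be the degrees of the basis vectors. Then (1) holds, and $\overline{A}_c$ represents the induced map $\gr U\to\gr V$ of degree $-m_c$.

Suppose that $\overline{L}$ is not full. Then there are subspaces $U'\subset\gr U$ and $V'\subset\gr V$ with $\dim V'<\dim U'$ and $\overline{A}_cU'\subset V'$ for all $c$. Replace each of them by the span of the top homogeneous components of its elements. This preserves the dimensions, and it preserves the inclusions because the $\overline{A}_c$ are homogeneous. So we may assume that $U'=\bigoplus_eU'_e$ and $V'=\bigoplus_eV'_e$ are graded.

Let $\widetilde{U}_e$ be the inverse image of $U'_{e+1}$ under $U_{e+1}\to U_{e+1}/U_e$, and define $\widetilde{V}_e$ in the same way. These are filtrations, since $U_e\subset\widetilde{U}_e\subset U_{e+1}$ and likewise for $V$. They form an admissible pair, since $\overline{A}_cU'_{e+1}\subset V'_{e+1-m_c}$. The corresponding sum is $\mu+\dim V'-\dim U'<\mu$, a contradiction.
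\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Chain quivers}\label{sec:Chain}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section, we introduce a class of colored quivers with values in a ring, for which the action of the free algebra extends to the free field. We fix a noetherian $K$-algebra $B$ and an embedding $\iota\colon D_C\to B$ of $K$-algebras, and we put $y_c=\iota(s_c)$.

For $m\in\mbZ$, let $\mbA_{\leq m}$ be the set of matrices $(a_{ij})_{i,j\in\mbZ}$ over $B$ with $a_{ij}=0$ whenever $i-j>m$. Put $\mbA(B)=\bigcup_m\mbA_{\leq m}$. Each entry of a product of two such matrices is a finite sum, so $\mbA(B)$ is a $K$-algebra with $\mbA_{\leq m}\mbA_{\leq m'}\subset\mbA_{\leq m+m'}$. We identify $B$ with the ring of scalar matrices.

Let $T_{\leq e}$ be the right $B$-module of columns $(b_i)_{i\in\mbZ}$ with $b_i=0$ for $i>e$, and put $T=\bigcup_eT_{\leq e}$. The algebra $\mbA(B)$ acts on $T$ from the left. Write $x_j$ for the $j$th standard column, and let $\tau\in\mbA(B)$ be the invertible matrix with $\tau x_j=x_{j+1}$. It commutes with the scalar matrices. Finally, put
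\[
O(B)=\bigoplus_{j\geq0}x_jB,\qquad\text{so that}\qquad T=O(B)\oplus T_{\leq-1}.
\]
A matrix $a$ maps $O(B)$ into itself if and only if $a_{ij}=0$ whenever $i<0\leq j$.

\begin{Def}\label{Def:Chain}
A \emph{chain quiver} over $B$ is a family $\Gamma=(a_c)_{c\in C}$ of elements of $\mbA(B)$ such that the following conditions hold for every color $c$.
\begin{enumerate}
\item There is an integer $m_c\geq0$ with $a_c-y_c\tau^{m_c}\in\mbA_{\leq m_c-1}$.
\item $a_cO(B)\subset O(B)$.
\end{enumerate}
The color $c$ is \emph{idle} in $\Gamma$ if $a_c=y_c$.
\end{Def}

\begin{rem}
Draw a vertex for each integer, and an arrow $j\to i$ of color $c$ and value $(a_c)_{ij}$ for each nonzero entry of $a_c$. This is a valued colored quiver as in \cite[Definition 7.5]{Kanda}, except that the values lie in $B$. Condition (1) says that the arrow of color $c$ reaching furthest from any vertex advances by $m_c$ and has value $y_c$. Condition (2) says that no arrow leaves the nonnegative vertices. The module $O(B)$ is the analog of the module which \cite[Definition 7.6]{Kanda} attaches to the subquiver on those vertices.
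\end{rem}

The essential feature of the next result is that condition (1) places no restriction on the values of the shorter arrows.

\begin{Prop}\label{Prop:Action}
Let $\Gamma=(a_c)_{c\in C}$ be a chain quiver over $B$, and write $O=O(B)$.
\begin{enumerate}
\item There is a unique $K$-algebra homomorphism $\rho_\Gamma\colon D_C\to\mbA(B)$ with $\rho_\Gamma(s_c)=a_c$ for all $c\in C$.
\item If $0\neq r\in D_C$ and $\rho_\Gamma(r)O\subset O$, then $\rho_\Gamma(r)$ restricts to a split monomorphism $O\to O$ with finitely generated cokernel.
\item If all colors in $C'\subset C$ are idle, then $\rho_\Gamma(d)=\iota(d)$ for $d\in D_{C'}$. In particular, $\rho_\Gamma(d)O=O$ for nonzero $d\in D_{C'}$.
\end{enumerate}
\end{Prop}

\begin{proof}
(1) Let $L$ be a full linear $n\times n$ matrix, and let $L(a)$ be its image under $s_c\mapsto a_c$. By Remark \ref{rem:Free} (1), it suffices to prove that $L(a)$ is invertible. We may assume that $L$ has the form in Lemma \ref{Lem:Leading}, for the integers $m_c$ of Definition \ref{Def:Chain}. The matrix $Y=\iota(\overline{L})$ is invertible over $B$.

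Put $a_0=y_0=1$. If $v_\alpha+m_c<u_\beta$, then $\tau^{v_\alpha}a_c\tau^{-u_\beta}$ lies in $\mbA_{\leq-1}$. If $v_\alpha+m_c=u_\beta$, then it lies in $y_c+\mbA_{\leq-1}$. Therefore
\[
\diag(\tau^{v_1},\ldots,\tau^{v_n})\,L(a)\,\diag(\tau^{-u_1},\ldots,\tau^{-u_n})=Y(1-N),
\]
where $N$ is an $n\times n$ matrix with entries in $\mbA_{\leq-1}$. The entries of $N^l$ lie in $\mbA_{\leq-l}$. So $\sum_{l\geq0}N^l$ has only finitely many nonzero terms in each position, and it is a two-sided inverse of $1-N$.

(2) Keep the notation of (1). We first show that $O^n/L(a)O^n$ is finitely generated. For $e\in\mbZ$, put
\[
F_e=\{z\in O^n\mid z_\alpha\in T_{\leq e-v_\alpha}\text{ for all }\alpha\}.
\]
These modules are finitely generated, and their union is $O^n$. Let $e\geq e_0=\max_\beta u_\beta$ and $z\in F_e$. Define $b\in B^n$ by letting $b_\alpha$ be the coordinate of $z_\alpha$ in position $e-v_\alpha$. Put $b'=Y^{-1}b$, and define $z'\in O^n$ by $z'_\beta=x_{e-u_\beta}b'_\beta$. Then $L(a)z'$ belongs to $F_e$, and the coordinate of its $\alpha$th component in position $e-v_\alpha$ is $(Yb')_\alpha=b_\alpha$. Hence $z-L(a)z'\in F_{e-1}$. By induction,
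\[
O^n=L(a)O^n+F_{e_0-1},\qquad\text{and so}\qquad L(a)^{-1}O^n=O^n+L(a)^{-1}F_{e_0-1}.
\]

Consider the matrices $g\in\mbA(B)$ such that $gO\subset O+G$ for some finitely generated submodule $G$ of $T$. They form a subalgebra. It contains every $a_c$ and, by the last equality, every entry of $L(a)^{-1}$. By Remark \ref{rem:Free} (1), it contains $\rho_\Gamma(D_C)$.

Now put $g=\rho_\Gamma(r)$. We have $O\subset g^{-1}O\subset O+G$ with $G$ finitely generated. As $B$ is noetherian, $O/gO\cong g^{-1}O/O$ is finitely generated. The composite of $g^{-1}\colon O\to T$ with the projection $T\to O$ is a left inverse of $g\colon O\to O$.

(3) The homomorphisms $\rho_\Gamma$ and $\iota$ agree on $S_{C'}$, and hence on $D_{C'}$.
\end{proof}

Left modules will be treated by reflecting the quiver.

\begin{rem}\label{rem:Reflection}
Define $a^\dagger$ by $(a^\dagger)_{ij}=a_{-1-j,-1-i}$. This gives an anti-isomorphism $\mbA(B)\to\mbA(B^{\op})$. It preserves each $\mbA_{\leq m}$ and fixes $\tau$ and the scalar matrices. Since the set of positions with $i<0\leq j$ is also preserved, we have $aO(B)\subset O(B)$ if and only if $a^\dagger O(B^{\op})\subset O(B^{\op})$.

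Equip $B^{\op}$ with the embedding $d\mapsto\iota(d^*)$ of $D_C$, which sends $s_c$ to $y_c$. Then $\Gamma=(a_c)_c$ is a chain quiver over $B$ if and only if $\Gamma^\dagger=(a_c^\dagger)_c$ is one over $B^{\op}$. They have the same idle colors. The uniqueness in Proposition \ref{Prop:Action} (1) gives $\rho_{\Gamma^\dagger}(d^*)=\rho_\Gamma(d)^\dagger$.
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Construction of noetherian domains}\label{sec:Construction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section, we choose the shorter arrows so as to obtain an adapted domain. Let $\kappa\geq|K|$ be an infinite cardinal with $\kappa^{\aleph_0}=\kappa$, and assume that $|C|=\kappa$. There are arbitrarily large such cardinals, since $(2^\nu)^{\aleph_0}=2^\nu$ for infinite $\nu$.

\begin{Def}
A $K$-algebra is \emph{large} if it is noetherian, has cardinality $\kappa$, and has a subalgebra isomorphic to $D_C$.
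\end{Def}

Let $\{B_\lambda\}_{\lambda\in\Lambda}$ be a family of large algebras with $0<|\Lambda|\leq\kappa$. Fix embeddings $D_C\to B_\lambda$, and write $y_c$ for the image of $s_c$ in any of them. Put
\[
\mcG=\prod_{\lambda\in\Lambda}\Mod B_\lambda,\qquad O_\lambda=O(B_\lambda),\qquad O=(O_\lambda)_{\lambda\in\Lambda}.
\]
Then $O$ is projective, and every noetherian object of $\mcG$ is a quotient of it.

\begin{Def}\label{Def:Ring}
For a family of chain quivers $\Gamma_\lambda=(a_{c,\lambda})_{c\in C}$ over the $B_\lambda$, put
\[
R(\{\Gamma_\lambda\})=\{d\in D_C\mid\rho_{\Gamma_\lambda}(d)O_\lambda\subset O_\lambda\text{ for all }\lambda\in\Lambda\}.
\]
This is a subalgebra of $D_C$ which contains $S_C$ and acts on $O$. The family is \emph{locally finite} if each color is idle in all but finitely many $\Gamma_\lambda$. It is \emph{dense} if for all $\pi$ and $q$ as in (A3), there is a color $c$ with $\pi s_c=q$.
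\end{Def}

\begin{Lem}\label{Lem:Adapted}
If $\{\Gamma_\lambda\}$ is locally finite and dense, then $R=R(\{\Gamma_\lambda\})$ is adapted to $O$.
\end{Lem}

\begin{proof}
Let $0\neq r\in R$. By Proposition \ref{Prop:Action} (2), $r$ acts on each $O_\lambda$ as a split monomorphism with finitely generated cokernel. Take a finite set $C'\subset C$ with $r\in D_{C'}$. For almost all $\lambda$, every color in $C'$ is idle in $\Gamma_\lambda$, and then $rO_\lambda=O_\lambda$ by Proposition \ref{Prop:Action} (3). This proves (A1).

If $s\in R$ and $sO\subset rO$, then $\rho_{\Gamma_\lambda}(r^{-1}s)O_\lambda\subset O_\lambda$ for all $\lambda$. So $r^{-1}s\in R$, which proves (A2). Density gives (A3).
\end{proof}

\begin{Lem}\label{Lem:Dense}
Let $C'\subset C$ have cardinality $\kappa$. There are matrices $a_{c,\lambda}$, for $c\in C'$ and $\lambda\in\Lambda$, which satisfy the conditions of Definition \ref{Def:Chain} and have the following properties.
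\begin{enumerate}
\item For each $c\in C'$, we have $a_{c,\lambda}=y_c$ for almost all $\lambda$.
\item Every family of chain quivers which uses these matrices for the colors in $C'$ is dense.
\end{enumerate}
\end{Lem}

\begin{proof}
Consider the pairs $(W,q)$, where $W$ is a subobject of $O$ with $O/W$ noetherian and $q\colon O\to O/W$ is a morphism. The set $\Lambda_W=\{\lambda\mid W_\lambda\neq O_\lambda\}$ is finite. Each $W_\lambda$ is countably generated because $B_\lambda$ is noetherian, and each $q_\lambda$ is determined by countably many values. So there are at most $\kappa^{\aleph_0}=\kappa$ such pairs. Choose a surjection from $C'$ onto the set of them.

Let $c\in C'$ be sent to $(W,q)$, and let $\pi\colon O\to O/W$ be the canonical morphism. For $\lambda\notin\Lambda_W$, put $a_{c,\lambda}=y_c$. For $\lambda\in\Lambda_W$, choose $m\geq1$ such that $\pi_\lambda$ maps $\bigoplus_{i=0}^{m-1}x_iB_\lambda$ onto $O_\lambda/W_\lambda$. Since $O_\lambda$ is free, there is a $B_\lambda$-linear map
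\[
p\colon O_\lambda\to\bigoplus_{i=0}^{m-1}x_iB_\lambda
\qquad\text{with}\qquad
\pi_\lambda\circ p=q_\lambda-\pi_\lambda\circ(y_c\tau^m)|_{O_\lambda}.
\]
Regard $p$ as a matrix whose columns of negative index are zero. Its nonzero entries are in positions with $0\leq i<m$ and $j\geq0$, so $p\in\mbA_{\leq m-1}$. Hence
\[
a_{c,\lambda}=y_c\tau^m+p
\]
satisfies the conditions of Definition \ref{Def:Chain}. By construction, $\pi s_c=q$ holds in every component.
\end{proof}

We can now prove the realization theorem.

\begin{Thm}\label{Thm:Realization}
Let $\{B_\lambda\}_{\lambda\in\Lambda}$ be a nonempty family of at most $\kappa$ large algebras. There exists a large simple domain $R$ with the following properties.
\begin{enumerate}
\item $\Tors R$ is equivalent to $\prod_\lambda\Mod B_\lambda$, and all torsion $R$-modules are divisible.
\item If every $B_\lambda$ is a right QI-ring, then so is $R$.
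\item $\ASpec(\Mod R)$ is obtained by adjoining a least element to the disjoint union of the partially ordered sets $\ASpec(\Mod B_\lambda)$.
\item $\Kdim R=\sup_\lambda(\Kdim B_\lambda+1)$ and $\gldim R=1+\sup_\lambda\gldim B_\lambda$.
\item Assertions \textnormal{(1)--(4)} also hold for $R^{\op}$ and the family $\{B_\lambda^{\op}\}$.
\end{enumerate}
\end{Thm}

\begin{proof}
Divide $C$ into three sets $C_0$, $C_1$, and $C_2$ of cardinality $\kappa$. Define chain quivers $\Gamma_\lambda$ as follows.
\begin{enumerate}
\item[(a)] The colors in $C_0$ are idle in every $\Gamma_\lambda$.
\item[(b)] For $c\in C_1$, the matrices $a_{c,\lambda}$ are given by Lemma \ref{Lem:Dense} for $\{B_\lambda\}$.
\item[(c)] For $c\in C_2$, the matrices $a_{c,\lambda}^\dagger$ are given by Lemma \ref{Lem:Dense} for $\{B_\lambda^{\op}\}$.
\end{enumerate}
By Remark \ref{rem:Reflection}, both $\{\Gamma_\lambda\}$ and $\{\Gamma_\lambda^\dagger\}$ are locally finite dense families of chain quivers. Put $R=R(\{\Gamma_\lambda\})$. The same remark shows that
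\[
R(\{\Gamma_\lambda^\dagger\})=\{r^*\mid r\in R\}\cong R^{\op}.
\]
By Lemma \ref{Lem:Adapted}, $R$ is adapted to $O$, and $R^{\op}$ is adapted to the object $(O(B_\lambda^{\op}))_\lambda$ of $\prod_\lambda\Mod B_\lambda^{\op}$.

Theorem \ref{Thm:Recognition} now shows that $R$ is a simple noetherian domain and that (1) holds on both sides. By Proposition \ref{Prop:Action} (3), we have $D_{C_0}\subset R\subset D_C$. Since $D_{C_0}\cong D_C$, the algebra $R$ is large. Assertions (2) and (3) follow on both sides from Proposition \ref{Prop:Transfer}; for (3), note that a monoform object of $\mcG$ has only one nonzero component. Since torsion modules on either side are divisible, all of Proposition \ref{Prop:Dimension} applies to $R$ and to $R^{\op}$. This gives (4) on both sides.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Examples of QI-rings}\label{sec:Examples}
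%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section, we construct the rings announced in the introduction.

\subsection{Non-hereditary QI-rings}

The ring produced by Theorem \ref{Thm:Realization} is large for the same cardinal $\kappa$, so the theorem can be iterated. By a \emph{tree} we mean a partially ordered set with a least element in which the elements below any given element form a finite chain.

\begin{Thm}\label{Thm:QI}\leavevmode
\begin{enumerate}
\item For every ordinal $\alpha$, there exists a $K$-algebra which is a simple noetherian domain and a left and right QI-ring, and whose left and right Krull dimensions are $\alpha$. Its global dimension is $\alpha$ if $\alpha$ is finite, and is infinite otherwise.
\item Let $P$ be a tree satisfying the ascending chain condition. There exists a $K$-algebra $R$ which is a simple noetherian domain and a left and right QI-ring, and for which $\ASpec(\Mod R)$ and $\ASpec(\Mod R^{\op})$ are isomorphic to $P$.
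\end{enumerate}
\end{Thm}

\begin{proof}
(1) Take $\kappa\geq|\alpha|$. The division ring $R_0=D_C$ is large, is QI on both sides, and has Krull dimension and global dimension zero. For $0<\beta\leq\alpha$, define $R_\beta$ recursively by applying Theorem \ref{Thm:Realization} to $\{R_\gamma\}_{\gamma<\beta}$. By induction, $R_\beta$ is a large simple domain which is QI on both sides. On either side, we have
\[
\Kdim R_\beta=\sup_{\gamma<\beta}(\gamma+1)=\beta,\qquad
\gldim R_\beta=1+\sup_{\gamma<\beta}\gldim R_\gamma.
\]
Thus $R_\alpha$ has the required properties.

(2) Take $\kappa\geq|P|$. The ascending chain condition allows us to define rings $R^p$, for $p\in P$, by recursion from above. If $p$ is maximal, put $R^p=D_C$. Otherwise, obtain $R^p$ by applying Theorem \ref{Thm:Realization} to the rings $R^{p'}$, where $p'$ runs over the immediate successors of $p$.

Write $V(p)=\{p''\in P\mid p\leq p''\}$. Since $P$ is a tree, the partially ordered set $V(p)\setminus\{p\}$ is the disjoint union of the $V(p')$. By induction, $R^p$ is QI on both sides, and both its atom spectra are isomorphic to $V(p)$. Now let $p$ be the least element of $P$.
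\end{proof}

\begin{ex}
Two steps suffice to refute Boyle's conjecture. Let $K=\mathbb{Q}$ and $\kappa=2^{\aleph_0}$. Apply Theorem \ref{Thm:Realization} to the single ring $D_C$ to obtain a ring $B$, and then to the single ring $B$ to obtain a ring $R$. We have
\[
\Tors B\simeq\Mod D_C,\qquad\Tors R\simeq\Mod B.
\]
The ring $R$ is a simple noetherian domain of cardinality $2^{\aleph_0}$ which is QI on both sides and has global dimension two. Its atom spectrum is a chain of three elements. The $R$-module corresponding to $B$ is finitely generated and divisible, but it is not injective.
\end{ex}

\subsection{A one-sided PCI-domain}

The conditions of Definition \ref{Def:Adapted} involve only the action on the nonnegative vertices. We exploit this by comparing chain quivers which differ only by a loop at the vertex $-1$.

\begin{Thm}\label{Thm:PCI}
There exists a $K$-algebra $R$ with the following properties.
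\begin{enumerate}
\item $R$ is a simple right noetherian right hereditary domain. It is a right PCI-ring and a right QI-ring, and in particular a right V-ring.
\item $R$ is not left Ore, and no nonzero finitely generated left $R$-module is injective.
\end{enumerate}
In particular, $R$ is not a left V-ring, a left QI-ring, or a left PCI-ring.
\end{Thm}

\begin{proof}
Let $\Lambda$ have one element, let $B=D_C$, and write $O=O(B)$. Divide $C$ into two sets $C_1$ and $C_2$ of cardinality $\kappa$. Define a chain quiver $\Gamma=(a_c)_c$ by using Lemma \ref{Lem:Dense} for the colors in $C_1$ and putting $a_c=y_c\tau$ for $c\in C_2$.

Let $\varepsilon\in\mbA_{\leq0}$ be the matrix whose only nonzero entry is $1$ in position $(-1,-1)$. For $b\in C_2$, let $\Gamma^b$ be obtained from $\Gamma$ by replacing $a_b$ with $y_b\tau+\varepsilon$. Since $\varepsilon O=0$, this is a chain quiver, and each color acts on $O$ as it does in $\Gamma$. Write $\rho=\rho_\Gamma$ and $\rho_b=\rho_{\Gamma^b}$, and put
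\[
R=\{d\in D_C\mid\rho(d)O\subset O\text{ and }\rho_b(d)|_O=\rho(d)|_O\text{ for all }b\in C_2\}.
\]
This is a subalgebra of $D_C$ containing $S_C$.

(1) We claim that $R$ is adapted to $O$. Condition (A1) follows from Proposition \ref{Prop:Action} (2), and (A3) from the choice of the colors in $C_1$. Let $r,s\in R$ with $r\neq0$ and $sO\subset rO$. For $z\in O$, take $z'\in O$ with $\rho(s)z=\rho(r)z'$. Then also $\rho_b(s)z=\rho_b(r)z'$ for every $b\in C_2$. Hence
\[
\rho(r^{-1}s)z=z'=\rho_b(r^{-1}s)z.
\]
Thus $r^{-1}s\in R$, and (A2) holds.

By Theorem \ref{Thm:Recognition}, $R$ is simple and right noetherian, and $\Tors R\simeq\Mod D_C$. It is right hereditary by Proposition \ref{Prop:Dimension} (2). Since every $D_C$-module is injective, Proposition \ref{Prop:Transfer} shows that $R$ is right QI and that all torsion $R$-modules are injective. A cyclic module not isomorphic to $R$ is torsion, so $R$ is right PCI.

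(2) We show that the elements $s_c$, for $c\in C_2$, are left linearly independent over $R$. Suppose that $\sum_{c\in J}r_cs_c=0$, where $J\subset C_2$ is finite and $r_c\in R$. Fix $b\in J$. For $c\in J$, we have
\[
\rho(s_c)x_{-1}=x_0y_c,\qquad
\rho_b(s_c)x_{-1}=x_0y_c+\delta_{b,c}\,x_{-1}.
\]
Apply $\rho$ and $\rho_b$ to the relation and evaluate at $x_{-1}$. This gives
\[
\sum_{c\in J}\rho(r_c)(x_0y_c)=0,\qquad
\sum_{c\in J}\rho_b(r_c)(x_0y_c)+\rho_b(r_b)x_{-1}=0.
\]
The two sums are equal, because $x_0y_c\in O$ and $r_c\in R$. Hence $\rho_b(r_b)x_{-1}=0$. Since $\rho_b$ sends nonzero elements to invertible matrices, $r_b=0$.

Therefore $R$ has a left ideal $I$ which is free of rank $\kappa$, and $R$ is not left Ore. If $E$ is a nonzero injective left module, then the restriction map
\[
E\cong\Hom_R(R,E)\to\Hom_R(I,E)\cong E^\kappa
\]
is surjective, so $|E|\geq2^\kappa$. As $|R|=\kappa$, the module $E$ is not finitely generated.

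Finally, a simple left $R$-module is quasi-injective and cyclic, and it is not isomorphic to $R$ because $R$ is not a division ring. It is not injective by (2). This proves the last assertion.
\end{proof}

\end{document}
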